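\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}

\begin{document}
\title{Finite Time Singularities of the Pluriclosed Flow\\ on K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Streets--Tian existence conjecture for the pluriclosed flow on every compact K\"ahler manifold. From any pluriclosed initial metric, the flow is smooth for as long as the class $[\omega_0]-tc_1(M)$ contains a pluriclosed metric. We also show that Type I blow-up limits at the singular time are K\"ahler--Ricci shrinkers. When the limiting class blows down an exceptional divisor to a smooth point, the limit is the Feldman--Ilmanen--Knopf shrinker.
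\end{abstract}
\tableofcontents

\section{Introduction}

The pluriclosed flow was introduced by Streets and Tian \cite{ST10} to extend the K\"ahler--Ricci flow to Hermitian metrics with $\partial\bar\partial\omega=0$. Such metrics are called pluriclosed. On a compact complex manifold $M$ of dimension $n\ge2$ the flow is
\begin{equation}\label{flow}
\partial_t\omega=-\rho_B^{1,1}(\omega),\qquad \omega(0)=\omega_0,
\end{equation}
where $\rho_B$ is the Ricci form of the Bismut connection. Let $[0,T)$ be its maximal interval of existence. The Aeppli class of $\omega(t)$ is $[\omega_0]-tc_1(M)$, where $c_1(M)$ denotes the class of the Chern--Ricci forms. Hence $T\le T^*$, where
\[
T^*=\sup\{t\ge0:\ [\omega_0]-tc_1(M)\text{ contains a pluriclosed metric}\}.
\]

The basic problem about this flow is the conjecture of Streets and Tian that $T=T^*$ \cite[Conjecture 5.2]{ST13}. It underlies the program for complex surfaces described in \cite{S20}. For K\"ahler $\omega_0$ it is the theorem of Tian--Zhang \cite{TZ}, whose proof reduces the flow to a scalar equation. For other $\omega_0$ the potential is a one-form, and that proof does not apply.

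The conjecture has been confirmed under curvature or structural assumptions. These include backgrounds of nonpositive bisectional curvature \cite{S16}, other negativity conditions \cite{LS}, and certain generalized K\"ahler structures with split tangent bundle \cite{S18}. Garcia-Fernandez--Jordan--Streets \cite{GJS} treated Bismut-flat manifolds and minimal non-K\"ahler surfaces of nonnegative Kodaira dimension. To our knowledge it has remained open for arbitrary initial data on $\PP^2$, on K3 surfaces and on general surfaces of general type.

A second problem is to describe the singularity at time $T$. For the K\"ahler--Ricci flow, Type I blow-ups are shrinkers \cite{Na,EMT}. On surfaces every finite time singularity is of Type I \cite{CHM,CCHZ,XZ2}. In any dimension, Xu--Zhang \cite{XZ} showed that a Type I singularity blowing down a point is modeled on the FIK shrinker of \cite{FIK}. They localize the blow-up by the parabolic Schwarz lemma and read off the Chern numbers of curves in the limit from the original manifold. Then they apply the rigidity of long extremal rays to the Fano fibration of Sun--Zhang \cite{SZ}.

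We carry this strategy over to the pluriclosed flow. Its first step needs a bound for a scalar potential. Our bound for that potential also proves the existence conjecture on K\"ahler manifolds.

\begin{theorem}\label{main1}
Let $M$ be a compact complex manifold that admits a K\"ahler metric, and let $\omega_0$ be any pluriclosed metric on $M$. Then $T=T^*$. In particular, if $K_M$ is nef, the flow exists for all time.
\end{theorem}

Let $H$ be the torsion three-form of the Bismut connection. Using the Levi-Civita connection, we say that a flow with $T<\infty$ is of \emph{Type I} if
\begin{equation}\label{typeI}
|\Rm|+|\nabla H|+|H|^2\le \frac{C}{T-t}.
\end{equation}

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}, suppose that the flow is of Type I. Let $x\in M$ and $t_i\nearrow T$.
\begin{enumerate}
\item A subsequence of $(M,(T-t_i)^{-1}\omega(t_i),J,x)$ converges in the smooth Cheeger--Gromov sense to a complete K\"ahler--Ricci shrinker $X$ with bounded curvature.
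\item Suppose that $\pi:M\to Y$ is the blow-up of a compact K\"ahler manifold $(Y,\omega_Y)$ at finitely many points, that $[\omega_0]-Tc_1(M)=\pi^*[\omega_Y]$, and that $x$ lies on an exceptional divisor $E$. Then $X$ is the FIK shrinker on $\operatorname{Tot}\OO_{\PP^{n-1}}(-1)$.
\end{enumerate}
\end{theorem}

We do not treat manifolds without K\"ahler metrics. The bound \eqref{typeI} is a hypothesis of Theorem \ref{main2}, as it is in \cite{XZ}. Theorem \ref{main1} needs no such hypothesis.

\paragraph{Outline of the proof.}
Theorem \ref{main1} uses only the analytic part. We write
\[
\omega=\widehat\omega_t+\ddb\varphi+(da)^{1,1},
\]
with $\widehat\omega_t$ closed. In a suitable gauge the one-form $a$ is bounded in the evolving metric, and $\varphi$ satisfies the same heat equation as a K\"ahler--Ricci potential. The Schwarz lemma then gives $\log\Lambda\le C(1+\sup\varphi)$, where $\Lambda$ is the maximal trace of $\omega$ in a fixed metric.

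The difficulty is that $(da)^{1,1}$ has no sign, so the maximum principle does not bound $\varphi$ from above. We first bound $\varphi$ in $L^1$. Then we apply Jensen's formula on the holomorphic discs through a point. Since $\omega$ is pluriclosed, these discs have bounded area on average, and this gives
\[
\sup\varphi\le C\sqrt{\log\Lambda}.
\]
The two inequalities together bound $\Lambda$.

At a Type I singularity, the same estimate gives a Schwarz lemma with a loss smaller than any power of $T-t$. This is enough to localize the blow-up near $E$. The torsion disappears in the limit, so $X$ is a Fano fibration. In the algebraic part we show, following \cite{XZ}, that its extremal rays have length at least $n-1$. This forces $X\simeq\operatorname{Bl}_0\CC^n$.

\section{Preliminaries}
\subsection{Pluriclosed flow}
Write $\omega=\sqrt{-1}g_{j\bar k}dz^j\wedge d\bar z^k$. The Chern connection, its torsion and the trace of its torsion are
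\[
\Gamma^p_{ja}=g^{p\bar b}\partial_jg_{a\bar b},\qquad
\TT_{ja\bar b}=\partial_jg_{a\bar b}-\partial_ag_{j\bar b},\qquad
\vartheta_j=g^{a\bar b}\TT_{ja\bar b}.
\]
By \cite{ST10}, equation \eqref{flow} reads
\begin{equation}\label{local}
\partial_tg_{j\bar k}=\partial_j\partial_{\bar k}\log\det g-\partial_{\bar k}\vartheta_j-\partial_j\overline{\vartheta_k}
=-S_{j\bar k}+Q_{j\bar k}.
\end{equation}
Here $S_{j\bar k}=g^{a\bar b}R_{a\bar bj\bar k}$ is the second Chern--Ricci curvature, and
\[
Q_{j\bar k}=g^{a\bar b}g^{p\bar q}\TT_{ja\bar q}\overline{\TT_{kb\bar p}}\ge0,\qquad \tr Q=|\TT|^2.
\]
Using the Chern connection, put $\Delta=g^{a\bar b}\nabla_a\nabla_{\bar b}$ and $\Box=\partial_t-\Delta$.

For a fixed volume form $\Omega$, the trace of \eqref{local} gives
\begin{equation}\label{Feq}
\Box F=|\TT|^2-\tr_\omega\Ric(\Omega),\qquad F=\log\frac{\omega^n}{\Omega}.
\end{equation}
For a covariant tensor $\sigma$ with only unbarred indices, the term $S$ in \eqref{local} cancels the curvature in the Bochner formula. Thus
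\begin{equation}\label{bochner}
\Box|\sigma|^2=2\operatorname{Re}\langle\Box\sigma,\sigma\rangle-|\nabla^{1,0}\sigma|^2-|\nabla^{0,1}\sigma|^2-Q(\sigma,\sigma),
\end{equation}
where $Q$ acts on each index in turn.

Let $u:M\to(N,\omega_N)$ be a holomorphic map to a compact K\"ahler manifold, and put $e=\tr_\omega u^*\omega_N$. The same computation for $du$ gives $\Box e\le-|\nabla du|^2+Be^2$, with $B$ depending only on $\omega_N$. Since $|\partial e|^2\le e|\nabla du|^2$, we obtain the Schwarz inequality (compare \cite{S16})
\begin{equation}\label{schwarz}
\Box\log e\le Be\qquad\text{where }e>0.
\end{equation}

From now on $M$ admits a K\"ahler metric. By the $\partial\bar\partial$-lemma, every pluriclosed metric can be written as $\omega=\chi+(da)^{1,1}$, with $\chi$ a closed real $(1,1)$-form and $a$ a real one-form. This identifies Aeppli classes with ordinary $(1,1)$-classes. For surfaces the last assertion of the next lemma goes back to Buchdahl and Lamari.

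\begin{lemma}\label{class}
Put $\Sigma=\chi+da$. Let $V$ be a $p$-dimensional complex submanifold, $\eta$ a semipositive $(1,1)$-form, and $0\le k\le p$. Then
\begin{equation}\label{positive}
\Sigma^k\wedge\eta^{p-k}\ge\omega^k\wedge\eta^{p-k}\quad\text{on }V.
\end{equation}
Moreover, $[\chi]$ is a K\"ahler class.
\end{lemma}
\begin{proof}
We have $\Sigma=\omega+\sigma+\bar\sigma$ with $\sigma$ of type $(2,0)$. The $(k,k)$-part of $\Sigma^k$ is $\omega^k$ plus positive multiples of $\omega^{k-2l}\wedge\sigma^l\wedge\bar\sigma^l$. The forms $\sigma^l\wedge\bar\sigma^l$ are positive, which gives \eqref{positive}.

By Stokes' theorem, $\int_V\chi^p=\int_V\Sigma^p>0$ for every irreducible $p$-dimensional subvariety $V$. The same holds along the segment from $\omega$ to a K\"ahler metric. By Demailly--P\u aun \cite{DP}, the K\"ahler cone is a connected component of the set of classes with this positivity property. So it contains $[\chi]$.
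\end{proof}

We use the following extension theorem. The form in its statement is the torsion potential of \cite{S16,JS}, up to a constant factor and smooth background terms.

\begin{theorem}[\cite{S16,JS}]\label{extension}
Let $\omega(t)$ solve \eqref{flow} on $[0,T_0)$ with $T_0<T^*$. Suppose that $\omega(t)$ is uniformly equivalent to $\omega_0$ and that the $(2,0)$-form $\int_0^t\partial\vartheta\,ds$ is uniformly bounded. Then the solution extends smoothly beyond $T_0$.
\end{theorem}

\subsection{Generalized Ricci flow}
Let $\tilde g$ be twice the Riemannian metric of $\omega$, and scale $H$ accordingly. Pull back by the diffeomorphisms generated by a fixed multiple of the Lee vector field. Then $(\tilde g,H)$ solves the generalized Ricci flow
\[
\partial_t\tilde g=-2\Ric+\tfrac12H^2,\qquad \partial_tH=-dd^*H,
\]
and $\Box$ becomes $\partial_t-\Delta_{\tilde g}$; see \cite{ST13,GS}. Also $|H|^2=c_0|\TT|^2$ for a constant $c_0>0$. We transport all quantities back to the original flow.

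The \emph{dilaton} $P$ is defined by $\Box P=\frac16|H|^2$ and $P(0)=0$. A \emph{conjugate heat flow} is a family of smooth positive probability measures $\nu_t$ such that $\frac d{dt}\int u\,d\nu_t=\int\Box u\,d\nu_t$ for all smooth $u$. Given a constant $T_1$, put $\tau=T_1-t$ and write $\nu_t=(4\pi\tau)^{-n}e^{-f}dV_{\tilde g}$. Set
\[
\mathcal W=\int_M\Big[\tau\big(|\nabla f|^2+R-\tfrac1{12}|H|^2\big)+f-2n\Big]d\nu_t.
\]

\begin{theorem}[Streets \cite{S22}]\label{GRF}
The function $R^P=R-\frac1{12}|H|^2+2\Delta_{\tilde g}P-|\nabla P|^2$ satisfies $\Box R^P\ge0$. Along every conjugate heat flow,
\begin{equation}\label{entropy}
\frac d{dt}\Big(\mathcal W+\int_MP\,d\nu_t\Big)\ge2\tau\int_M\Big|\Ric-\tfrac14H^2+\nabla^2f-\frac{\tilde g}{2\tau}\Big|^2d\nu_t.
\end{equation}
\end{theorem}

In particular $R^P\ge-C$. Put $\mu=e^{-P}\omega^n$. The volume form evolves at the rate $-R+\frac14|H|^2$. Integrating by parts, we get for every smooth $u\ge0$
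\begin{equation}\label{mass}
\frac d{dt}\int_Mu\,d\mu=\int_M(\Box u-R^Pu)\,d\mu\le\int_M(\Box u+Cu)\,d\mu.
\end{equation}

\subsection{Shrinkers and extremal rays}
A K\"ahler--Ricci shrinker is a complete K\"ahler manifold $(X,\omega_X)$ with $\Ric(\omega_X)+\ddb f=\omega_X$ and $\nabla f$ real holomorphic.

\begin{theorem}[{\cite[Theorem 3.1]{SZ}}]\label{fibration}
A shrinker $X$ is quasi-projective. It has a surjective projective morphism $q:X\to W$, with connected fibers, onto a normal affine variety, and $-K_X$ is $q$-ample. The flow of $\nabla f$ descends to $W$ and acts with positive weights on the maximal ideal of a point $o$.
\end{theorem}

Every orbit in $W\setminus\{o\}$ is therefore unbounded. If $W$ is smooth at $o$, then $W\simeq\CC^{\dim W}$; see \cite[\S2.2]{XZ}.

The cone $\overline{\operatorname{NE}}(X/W)$ is spanned by finitely many extremal rays, and each has a contraction over $W$ \cite[Theorem 3.25]{KM}. The length $l(R)$ of a ray $R$ is the least anticanonical degree of a rational curve in $R$. We use two facts about a birational contraction of $R$, in the relative form stated in \cite[\S1.B]{HN}.
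\begin{itemize}
\item If $D$ is a component of the exceptional locus and $G\subset D$ is a component of a nontrivial fiber, then $\dim D+\dim G\ge n+l(R)-1$. This is the Ionescu--Wi\'sniewski inequality.
\item If a divisor is contracted to a point and $l(R)=n-1$, then the contraction is the blow-up of a smooth point \cite[Theorem 5.1]{AO}.
\end{itemize}

\section{Analytic part}
\subsection{A bounded one-form and a scalar potential}
Choose a K\"ahler metric $h\in[\omega_0]$ by Lemma \ref{class}. Fix a volume form $\Omega$ and put $\widehat\omega_t=h-t\Ric(\Omega)$.

The one-form reduction of the flow, its splitting by a choice of gauge, and the inequality for $\beta$ below are due to Streets \cite{S16}. The inequality for $\gamma$ is the counterpart of the Bochner formula for the Hodge heat equation along the Ricci flow, which is used for instance in \cite{LZ}. We give the full computation.

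\begin{lemma}\label{gauge}
On $[0,T)$ there are a real function $\varphi$ with $\varphi(0)=0$ and a $(1,0)$-form $\gamma$ such that
\begin{gather}
g_{j\bar k}=\widehat g_{j\bar k}+\partial_j\partial_{\bar k}\varphi+\partial_{\bar k}\gamma_j+\partial_j\overline{\gamma_k},\label{decomp}\\
\Box\varphi=F-n+\tr_\omega\widehat\omega_t.\label{phieq}
\end{gather}
With $\beta_{jk}=\partial_j\gamma_k-\partial_k\gamma_j$, one has $\Box|\gamma|^2\le0$ and $\Box|\beta|^2\le-|\TT|^2$. Consequently
\begin{equation}\label{bounds}
|\gamma|_\omega+|\beta|_\omega\le C,\qquad 0\le P\le C.
\end{equation}
\end{lemma}
\begin{proof}
Choose $\gamma(0)$ so that \eqref{decomp} holds at $t=0$, and put $\gamma^0=\gamma(0)-\int_0^t\vartheta\,ds$. Let $v$ be the complex solution of $\Box v=g^{a\bar b}\partial_{\bar b}\gamma^0_a$ with $v(0)=0$. Define
\[
\gamma=\gamma^0+\partial v,\qquad \varphi=\int_0^tF\,ds-v-\bar v.
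\]
The function $v$ cancels in \eqref{decomp}, so \eqref{decomp} follows by integrating \eqref{local}.

Put $\eta=g^{a\bar b}\partial_{\bar b}\gamma_a$. Then $\partial_tv=\eta$, and hence
\[
\partial_t\gamma=-\vartheta+\partial\eta,\qquad \partial_t\varphi=F-\eta-\bar\eta.
\]
The trace of \eqref{decomp} is $n=\tr_\omega\widehat\omega_t+\Delta\varphi+\eta+\bar\eta$. This proves \eqref{phieq}.

Since $\widehat\omega_t$ is closed, \eqref{decomp} gives $\TT_{jk\bar b}=\partial_{\bar b}\beta_{jk}$. Using $\partial_jg^{p\bar b}=-\Gamma^p_{ja}g^{a\bar b}$, we compute
\[
\partial_t\gamma_j=g^{a\bar b}\big(\partial_a\partial_{\bar b}\gamma_j-\Gamma^p_{ja}\partial_{\bar b}\gamma_p\big)
=\Delta\gamma_j-g^{a\bar b}g^{p\bar q}\TT_{ja\bar q}\,\partial_{\bar b}\gamma_p.
\]
At a point where $g$ is the identity, put $A_{ap}=\sum_j\TT_{ja\bar p}\overline{\gamma_j}$. Then $Q(\gamma,\gamma)=\sum|A_{ap}|^2$, and \eqref{bochner} becomes
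\[
\Box|\gamma|^2=-|\nabla^{1,0}\gamma|^2-\sum_{a,p}\big|\partial_{\bar a}\gamma_p+\overline{A_{ap}}\big|^2\le0.
\]

Next, $\partial\beta=0$ gives
\[
\partial_t\beta_{jk}=\partial_k\vartheta_j-\partial_j\vartheta_k
=g^{a\bar b}\big(\partial_a\partial_{\bar b}\beta_{jk}+\Gamma^p_{ja}\TT_{kp\bar b}-\Gamma^p_{ka}\TT_{jp\bar b}\big).
\]
The expression for $\Delta\beta_{jk}$ is the same, with the lower indices of each $\Gamma$ interchanged. Therefore
\[
\Box\beta_{jk}=g^{a\bar b}g^{p\bar q}\big(\TT_{ja\bar q}\TT_{kp\bar b}-\TT_{ka\bar q}\TT_{jp\bar b}\big)=0.
\]
Now \eqref{bochner} gives $\Box|\beta|^2\le-|\nabla^{0,1}\beta|^2=-|\TT|^2$. The maximum principle for $|\gamma|^2$, $|\beta|^2$, $-P$ and $P+\frac{c_0}6|\beta|^2$ proves \eqref{bounds}.
\end{proof}

Put $a=\sqrt{-1}(\bar\gamma-\gamma)$. Then \eqref{decomp} reads $\omega=\widehat\omega_t+\ddb\varphi+(da)^{1,1}$. The closed form
\[
\Sigma=\widehat\omega_t+\ddb\varphi+da
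\]
is cohomologous to $\widehat\omega_t$, and $|\Sigma|_\omega\le C$ by \eqref{bounds}.

\subsection{The upper bound for the potential}\label{upper}
In this subsection we assume that, for some $T'>0$, the class $[\omega_0]-T'c_1(M)$ contains a closed semipositive form $\chi$ with $\int_M\chi^n>0$. Choose $\Omega$ so that $\widehat\omega_{T'}=\chi$. Then
\[
\widehat\omega_t=(1-t/T')h+(t/T')\chi.
\]
We consider $t<\min(T,T')$, and all constants are independent of $t$.

\begin{lemma}\label{elementary}
We have
\begin{equation}\label{super}
\Box\varphi\ge\tfrac12\tr_\omega\widehat\omega_t+n\log(1-t/T')-C.
\end{equation}
There is a constant $C_0$ such that $u:=\varphi+C_0$ satisfies $u\ge1$ and $F\le Cu$.
\end{lemma}
\begin{proof}
Apply $s-1\ge\log s$ to the eigenvalues of $\frac12\widehat\omega_t$ with respect to $\omega$. This gives
\[
F-n+\tfrac12\tr_\omega\widehat\omega_t\ge\log\frac{(\widehat\omega_t/2)^n}{\Omega}\ge n\log(1-t/T')-C,
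\]
which proves \eqref{super}. The logarithm is integrable in $t$, so $\varphi\ge-C$ by the maximum principle.

By \eqref{Feq}, \eqref{phieq} and Lemma \ref{gauge},
\[
\Box\big(tF-\varphi-nt+T'|\beta|^2\big)\le(t-T')|\TT|^2-\tr_\omega h\le0.
\]
Thus $tF\le\varphi+C$. Since $F$ is bounded for small $t$, we get $F\le Cu$.
\end{proof}

\begin{proposition}\label{L1}
We have $\int_M\omega^n\ge c>0$, $\int_M\tr_h\omega\,h^n\le C$ and $\int_M|\varphi|\,h^n\le C$.
\end{proposition}
\begin{proof}
By Stokes' theorem and \eqref{positive},
\[
c\le\int_M\widehat\omega_t^n=\int_M\Sigma^n\le C\int_M\omega^n,\qquad
\int_M\widehat\omega_t\wedge\omega^{n-1}\le\int_M\widehat\omega_t^n\le C.
\]
Also $\int_M\omega\wedge h^{n-1}=\int_M\widehat\omega_t\wedge h^{n-1}\le C$. This proves the first two assertions.

Let $\bar\varphi$ be the average of $\varphi$ with respect to $h^n$. By \eqref{decomp},
\[
\Delta_h\varphi=\tr_h\omega-\tr_h\widehat\omega_t-2\operatorname{Re}\big(h^{j\bar k}\partial_{\bar k}\gamma_j\big).
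\]
The first two terms on the right are bounded in $L^1(h^n)$. So is $|\gamma|_h$, because $|\gamma|_h^2\le|\gamma|_\omega^2\tr_h\omega$. The Green function of $h$ and its gradient are uniformly integrable in each variable. Integrating the last term by parts in Green's formula, we obtain
\begin{equation}\label{osc}
\int_M|\varphi-\bar\varphi|\,h^n\le C.
\end{equation}

It remains to bound $\bar\varphi$ from above. The measures $\mu$ and $\omega^n$ are uniformly equivalent by \eqref{bounds}. By \eqref{mass}, \eqref{phieq} and Lemma \ref{elementary},
\[
\frac d{dt}\int_Mu\,d\mu\le C\int_Mu\,d\mu+C\int_M\widehat\omega_t\wedge\omega^{n-1}\le C\int_Mu\,d\mu+C.
\]
Hence $\int_Mu\,\omega^n\le C$. For a large fixed $K$, the set $\{u\le K\}$ therefore has $\omega^n$-measure at least $c/2$. On this set $F\le CK$, so its $h^n$-measure is bounded below too. Now \eqref{osc} gives $\bar\varphi\le C$. Together with $\varphi\ge-C$, this proves the last assertion.
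\end{proof}

The next estimate is the main one. It is a length--area argument. The area bound in it is the Lelong--Jensen inequality for $\partial\bar\partial$-closed positive forms, which goes back to Skoda \cite{Sk}.

\begin{proposition}\label{key}
Let $\Lambda(t)=2+\sup_M\tr_h\omega(t)$. Then
\[
\sup_M\varphi(t)\le C\sqrt{\log\Lambda(t)}.
\]
\end{proposition}
\begin{proof}
Fix $t$ and $y\in M$. Choose coordinates $\{|z|<2\}$ centered at $y$ in which $h$ is equivalent to the Euclidean metric, uniformly in $y$. For a unit vector $v\in\CC^n$, let $D_v=\{\zeta v:|\zeta|<1\}$ and $A(v)=\int_{D_v}\omega$.

\emph{Step 1: the average of $A(v)$ is bounded.}
Let $\psi\ge0$ be a cutoff function supported in $\{|z|<2\}$ and equal to $1$ on $\{|z|\le1\}$. Put $\ell_\epsilon=\log(|z|^2+\epsilon)$. Since $\partial\bar\partial\omega=0$,
\[
\int\omega\wedge\ddb(\psi\ell_\epsilon)\wedge(\ddb\ell_\epsilon)^{n-2}=0.
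\]
The terms containing derivatives of $\psi$ are supported in $\{1\le|z|\le2\}$, where $\ell_\epsilon$ is uniformly smooth. Therefore
\[
\int\psi\,\omega\wedge(\ddb\ell_\epsilon)^{n-1}\le C\int_M\tr_h\omega\,h^n\le C.
\]
Fatou's lemma bounds $\int_{0<|z|<1}\omega\wedge(\ddb\log|z|^2)^{n-1}$. By Fubini's theorem for the projection to $\PP^{n-1}$, this integral is a fixed multiple of the average of $A(v)$.

\emph{Step 2: Jensen's formula on one disc.}
Fix a function $\kappa\ge0$ with compact support in the unit disc, smooth away from $0$, and equal to $-\log|\zeta|^2$ for $|\zeta|\le\frac12$. On $D_v$ we have $\ddb\varphi=\omega-\widehat\omega_t-da$. Let $dA$ be Euclidean area, and put $I(v)=\int_{1/2\le|\zeta|\le1}|\varphi(\zeta v)|\,dA$. The Poincar\'e--Lelong formula gives
\[
2\pi\varphi(y)\le CI(v)-\int_{D_v}\kappa\,(\omega-\widehat\omega_t-da)
\le CI(v)+C+\Big|\int_{D_v}d\kappa\wedge a\Big|.
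\]
Write $\omega|_{D_v}=w\,dA$. Then $w\le C\Lambda$. By \eqref{bounds}, the Euclidean norm of $a|_{D_v}$ is at most $C\sqrt w$. Also $|d\kappa|\le C/|\zeta|$. Split the disc at $r=\Lambda^{-1/2}$ and use Cauchy--Schwarz on the outer part:
\begin{align*}
\Big|\int_{D_v}d\kappa\wedge a\Big|
&\le C\int_{|\zeta|<r}\frac{\sqrt\Lambda}{|\zeta|}\,dA
+C\Big(\int_{r<|\zeta|<1}\frac{dA}{|\zeta|^2}\Big)^{1/2}A(v)^{1/2}\\
&\le C+C\sqrt{A(v)\log\Lambda}.
\end{align*}

\emph{Step 3: averaging.}
The average of $I(v)$ over $v$ is at most $C\int_M|\varphi|\,h^n$, which is bounded by Proposition \ref{L1}. The average of $\sqrt{A(v)}$ is bounded by Step 1. Hence $\varphi(y)\le C+C\sqrt{\log\Lambda}$. Since $\Lambda\ge2$, the proposition follows.
\end{proof}

\subsection{Type I limits are K\"ahler}
In this subsection we assume \eqref{typeI} and put $\tau=T-t$. We do not use the assumption of Section \ref{upper}. The proof adapts the entropy argument for Type I Ricci flows in \cite{MM}.

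\begin{proposition}\label{limit}
Assertion 1 of Theorem \ref{main2} holds.
\end{proposition}
\begin{proof}
Since $P$ is bounded, \eqref{entropy} bounds $\mathcal W$ from below at all times and all scales up to $T$. Perelman's argument \cite[\S4]{Pe} then shows that the flow is noncollapsed at scale $\sqrt\tau$.

The derivative estimates for the generalized Ricci flow \cite[Chapter 5]{GS} give scale invariant bounds for all derivatives of $\Rm$ and $H$. The Lee form and $\nabla J$ are algebraic in $H$ and $J$, so they obey such bounds too. Put $\tau_i=T-t_i$. A subsequence of the flows $\tau_i^{-1}\omega(T+\tau_is)$, based at $x$, converges smoothly to a complete pluriclosed flow on $X\times(-\infty,0)$. Its time slices have bounded curvature.

We construct a conjugate heat flow that stays near $x$. Let $d_t$ be the $\tilde g$-distance from $x$, and put $b=(d_t^2+\tau)^{1/2}$. We claim that
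\begin{equation}\label{barrier}
\Box b\ge-C\tau^{-1/2}
\end{equation}
in the sense of distributions. Where $d_t\ge\sqrt\tau$, this follows from \cite[Lemma 8.3(a)]{Pe}. That argument needs only $\partial_t\tilde g\ge-2\Ric$ and a curvature bound near $x$, and the change of gauge moves $x$ at speed at most $C\tau^{-1/2}$. Where $d_t\le\sqrt\tau$, Laplacian comparison and \eqref{typeI} give $\Box d_t^2\ge-C$, which again gives \eqref{barrier}.

Take $t'_j\nearrow T$. At time $t'_j$, choose a probability density proportional to the square of a standard cutoff function on $B(x,\sqrt{T-t'_j})$ plus a sufficiently small positive constant. By \eqref{typeI} and volume comparison, it satisfies $\mathcal W\le C$ and $\int b\,d\nu\le C\sqrt{T-t_j'}$. Let $\nu^j_t$, $t\le t_j'$, be the conjugate heat flow with this final value. By \eqref{entropy}, the equation for $P$ and \eqref{barrier},
\begin{gather}
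\int_0^{t_j'}\!\!\int_M\Big(\tau\Big|\Ric-\tfrac14H^2+\nabla^2f-\frac{\tilde g}{2\tau}\Big|^2+|H|^2\Big)d\nu^j_t\,dt\le C,\label{defect}\\
\int_Md_t\,d\nu^j_t\le C\sqrt\tau.\label{moment}
\end{gather}
The constants do not depend on $j$. By parabolic regularity, a subsequence converges smoothly to a conjugate heat flow $\nu_t$ on $M\times[0,T)$. It satisfies \eqref{moment}, and \eqref{defect} with $t_j'$ replaced by $T$.

The rescaled densities of $\nu_t$ have mass one and solve linear parabolic equations whose coefficients converge. A subsequence therefore converges locally smoothly on $X\times(-\infty,0)$. By \eqref{moment} the limit is nonzero at each time. So it is positive by the strong maximum principle, and the functions $f$ converge as well.

The integral \eqref{defect} is finite and scale invariant. For fixed $A$, its part over $A^{-1}\tau_i\le\tau\le A\tau_i$ tends to zero. Hence $H=0$ and $\Ric+\nabla^2f=\tilde g/(2|s|)$ on the limit. The first identity says that the limit is K\"ahler. The second then shows that $\nabla^2f$ is $J$-invariant and that the slice $s=-1$ is a K\"ahler--Ricci shrinker.
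\end{proof}

\subsection{Localization and the extrinsic diameter bound}
Assume now the hypotheses of Theorem \ref{main2}(2). Let $\Phi_i$ be the Cheeger--Gromov embeddings of an exhaustion of $X$ into $M$. Let $U$ be the inverse image of a small coordinate ball around the point $\pi(E)$, so that $K_U=(n-1)E$.

\begin{lemma}\label{localize}
The manifold $X$ is noncompact. Every compact $K\subset X$ satisfies $\Phi_i(K)\subset U$ for large $i$.
\end{lemma}
\begin{proof}
Apply Section \ref{upper} with $T'=T$ and $\chi=\pi^*\omega_Y$. By Proposition \ref{L1} the rescaled volumes tend to infinity, so $X$ is noncompact.

By \eqref{typeI} we have $|\partial_t\omega|_\omega\le C/\tau$, and so $\Lambda\le C\tau^{-C}$. Proposition \ref{key} gives $\varphi\le C(1+|\log\tau|)^{1/2}$.

Put $e=\tr_\omega\pi^*\omega_Y$. Since $\widehat\omega_t\ge c\,\pi^*\omega_Y$, inequalities \eqref{schwarz} and \eqref{super} give, for large $A$,
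\[
\Box(\log e-A\varphi)\le C(1+|\log\tau|).
\]
The right side is integrable in time. Thus $e\le Ce^{A\varphi}\le C\tau^{-1/2}$. The set $\Phi_i(K)$ lies within $\omega(t_i)$-distance $C_K\tau_i^{1/2}$ of $x$. Its image in $Y$ therefore lies within distance $C_K\tau_i^{1/4}$ of $\pi(E)$.
\end{proof}

The next lemma adapts \cite[Lemma 3.1]{XZ}.

\begin{lemma}\label{diameter}
There is a compact set $K_0\subset X$ with $E\subset\Phi_i(K_0)$ for large $i$.
\end{lemma}
\begin{proof}
The class of $\Sigma$ restricts to $\tau c_1(M)|_E$ on $E$. By \eqref{positive},
\[
\int_E\omega^{n-1}\le\int_E\Sigma^{n-1}=C\tau^{n-1}.
\]
So $E$ has bounded volume in the rescaled metrics.

The mean curvature of a complex submanifold is at most $C|\nabla J|$, which is bounded after rescaling. The rescaled metrics also have bounded geometry. The monotonicity formula thus gives $r,c>0$ such that every rescaled ball of radius $r$ centered on $E$ contains a part of $E$ of volume at least $c$. A maximal $2r$-separated subset of $E$ then has a bounded number of points. Since $E$ is connected and contains $x$, it lies within a bounded rescaled distance of $x$.
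\end{proof}

\section{Algebraic part}
We keep the hypotheses of Theorem \ref{main2}(2). Let $q:X\to W$ be the fibration of Theorem \ref{fibration}.

\subsection{Chern numbers and the birational contraction}
The divisibility in the next lemma is the key observation of \cite[\S4.2]{XZ}. We use the same identity to locate the compact curves of $X$, which is done in \cite{XZ} with a logarithmic Ricci potential.

\begin{lemma}\label{curves}
Every irreducible compact curve $\mathcal C\subset X$ meets $K_0$ and satisfies $-K_X\cdot\mathcal C\ge n-1$. Moreover $H_2(X,\mathbb Z)\ne0$.
\end{lemma}
\begin{proof}
Let $Z$ be an integral two-cycle in $X$. For large $i$, the complex structures $\Phi_i^*J$ and $J_X$ are homotopic near $Z\cup K_0$. By Lemma \ref{localize},
\begin{equation}\label{transfer}
-K_X\cdot Z=-K_M\cdot\Phi_{i*}Z=-(n-1)\,E\cdot\Phi_{i*}Z.
\end{equation}
The shrinker equation gives $-K_X\cdot\mathcal C>0$. By \eqref{transfer} this number is divisible by $n-1$, so it is at least $n-1$.

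If $\mathcal C$ were disjoint from $K_0$, then $\Phi_i(\mathcal C)$ would be disjoint from $E$ by Lemma \ref{diameter}. The right side of \eqref{transfer} would vanish, a contradiction.

Finally, the inverse image under $\Phi_i$ of a line in $E$ is a cycle in $K_0$ of anticanonical degree $n-1$. Its homology class is therefore nonzero.
\end{proof}

\begin{proposition}\label{birational}
The morphism $q$ is an isomorphism over $W\setminus\{o\}$, and $q^{-1}(o)$ has positive dimension.
\end{proposition}
\begin{proof}
A fiber of positive dimension is projective, so it contains a curve and meets $K_0$. The points of $W$ with such a fiber thus form a subset of the compact set $q(K_0)$. This subset is invariant under the soliton flow, so it is contained in $\{o\}$.

Since $X$ is noncompact, $W\ne\{o\}$. The fibers are connected and $W$ is normal, so $q$ is an isomorphism over $W\setminus\{o\}$. If $q^{-1}(o)$ were a point, then $X\simeq W\simeq\CC^n$. This contradicts $H_2(X,\mathbb Z)\ne0$.
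\end{proof}

\subsection{Rigidity of the extremal rays}
\begin{proposition}\label{rigid}
The manifold $X$ is biholomorphic to $\operatorname{Bl}_0\CC^n$.
\end{proposition}
\begin{proof}
By Proposition \ref{birational}, $\overline{\operatorname{NE}}(X/W)$ has an extremal ray, and every extremal ray $R$ has a birational contraction. With $D$ and $G$ as in the Ionescu--Wi\'sniewski inequality, Lemma \ref{curves} gives
\[
2n-2\ge\dim D+\dim G\ge n+l(R)-1\ge2n-2.
\]
Thus $l(R)=n-1$ and a divisor is contracted to a point. The contraction is therefore the blow-up of a smooth point. Denote its exceptional divisor by $D_R\simeq\PP^{n-1}$.

Fix $R$ and suppose that $q^{-1}(o)\ne D_R$. The fiber is connected and projective, so it contains a curve that meets $D_R$ without lying in it. Hence $D_R\cdot R'>0$ for some extremal ray $R'\ne R$. The divisors $D_R$ and $D_{R'}$ are then distinct and intersect.

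If $n\ge3$, their intersection contains a curve whose class lies in both rays, which is impossible. If $n=2$, they are intersecting $(-1)$-curves, and $(D_R+D_{R'})^2\ge0$. This contradicts the negative definiteness of the exceptional curves of $q$.

So $q^{-1}(o)=D_R$. The target of the contraction of $R$ is then finite and birational over the normal variety $W$, and hence equals $W$. Thus $W$ is smooth, $W\simeq\CC^n$, and $q$ is the blow-up of $o$.
\end{proof}

\section{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $T<T^*$, and choose $T'\in(T,T^*)$. By Lemma \ref{class}, the class $[\omega_0]-T'c_1(M)$ contains a K\"ahler form $\chi$. We apply Section \ref{upper} with this choice. Then $\widehat\omega_t\ge ch$, and $\log(1-t/T')$ is bounded on $[0,T)$.

Use \eqref{schwarz} for the identity map to $(M,h)$, together with \eqref{super}. For large $A$ we get $\Box(\log\tr_\omega h-A\varphi)\le C$. Hence
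\begin{equation}\label{lowerbound}
\tr_\omega h\le Ce^{A\varphi}.
\end{equation}
Since $\tr_h\omega\le Ce^F(\tr_\omega h)^{n-1}$, Lemma \ref{elementary} and Proposition \ref{key} give
\[
\log\Lambda\le C+C\sup_M\varphi\le C+C\sqrt{\log\Lambda}.
\]
So $\Lambda$ and $\varphi$ are bounded on $[0,T)$. By \eqref{lowerbound}, $C^{-1}h\le\omega\le Ch$.

By \eqref{bounds}, the form $\int_0^t\partial\vartheta\,ds=\partial\gamma(0)-\partial\gamma(t)$ is bounded as well. Theorem \ref{extension} extends the flow beyond $T$, a contradiction. Thus $T=T^*$.

If $K_M$ is nef, then $[\omega_0]-tc_1(M)$ is a K\"ahler class for every $t\ge0$, so $T^*=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion is Proposition \ref{limit}. Under the hypotheses of the second, Proposition \ref{rigid} gives $X\simeq\operatorname{Tot}\OO_{\PP^{n-1}}(-1)$. By \cite[Theorem E]{CDS}, a complete K\"ahler--Ricci shrinker with bounded Ricci curvature on this manifold is the FIK shrinker, up to biholomorphism.
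\end{proof}

\end{document}
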